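# The Delaunay–Voronoi discretization of Maxwell's equations is spectrally correct on every mesh of a convex domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the discretization of the de Rham complex with the diagonal Delaunay–Voronoi Hodge star. It is known as the covolume, mimetic or generalized Yee scheme, and as discrete exterior calculus (DEC). For every Delaunay mesh of a convex polytope whose cells fit in balls of radius $r$, we prove that the $j$-th positive discrete and exact eigenvalues satisfy $|1/\lambda_j^{\rm discrete}-1/\lambda_j|\le r^2$. This holds for every $j$, in every dimension and form degree, with no assumption on mesh quality. We deduce an explicit discrete Poincaré inequality, discrete compactness, error estimates for fields, and spectral convergence in discontinuous media. The proof deforms one mesh into another and controls the eigenvalues by a discrete Bochner inequality, which we derive from Prékopa's theorem.

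## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be bounded, open and convex. Let $d$ be the $L^2$ closure of the exterior derivative on compactly supported smooth forms, and let $\delta$ be its adjoint. For $0\le k<n$, the operator $d$ on $k$-forms has closed range and compact pseudo-inverse [22]. Write $\lambda_1^k(\Omega)\le\lambda_2^k(\Omega)\le\cdots$ for the positive eigenvalues of $\delta d$, with multiplicity. For $n=3$ and $k=1$ this is the Maxwell cavity problem
$$\operatorname{curl}\operatorname{curl}E=\lambda E\ \text{ in }\Omega,\qquad \nu\times E=0\ \text{ on }\partial\Omega .$$

Suppose $\overline\Omega$ is the convex hull of a finite set, and let $\mathcal T$ be the Delaunay tessellation of that set. Simplices with the same circumsphere are merged into one cell, so rectangular Yee grids are included. A discrete $k$-form is a cochain on the interior $k$-faces. The derivative $d$ is the coboundary, and $\delta$ is its adjoint for the norms
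$$\|u\|^2=\sum_\sigma\frac{|\sigma^*|}{|\sigma|}\,u(\sigma)^2,$$
where $\sigma^*$ is the Voronoi face dual to $\sigma$. Let $\lambda_j^k(\mathcal T)$ be the positive eigenvalues of $\delta d$, with $\lambda_j^k(\mathcal T)=\infty$ once they are exhausted. For $n=3$ and $k=1$, in the variables $u(\sigma)/|\sigma|$, this operator is the $\operatorname{curl}_V\operatorname{curl}_D$ of Adler, Cavanaugh, Hu and Zikatanov [1].

**Theorem 1.** *If every cell of $\mathcal T$ is contained in a ball of radius $r$, then*
$$\left|\frac1{\lambda_j^k(\mathcal T)}-\frac1{\lambda_j^k(\Omega)}\right|\le r^2\qquad\text{for all }j\ge1\text{ and }0\le k<n .$$

The mesh may contain arbitrarily thin slivers and be arbitrarily graded. Its circumcenters may lie outside their cells, or outside $\Omega$. The theorem has three immediate consequences.

* There are no spurious or missing modes, and every eigenvalue converges at second order.
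* Each computed eigenvalue $\Lambda=\lambda_j^k(\mathcal T)$ gives a guaranteed enclosure, in which the upper bound requires $r^2\Lambda<1$:
$$\frac{\Lambda}{1+r^2\Lambda}\le\lambda_j^k(\Omega)\le\frac{\Lambda}{1-r^2\Lambda}.$$
* Every cochain $u\perp\ker d$ satisfies $\|u\|^2\le\big(1/\lambda_1^k(\Omega)+r^2\big)\|du\|^2$.

Theorem 2 is a more general comparison principle, which also covers weighted Delaunay meshes. Corollary 3 treats natural boundary conditions and arbitrary point clouds. Theorem 10 treats fields and heterogeneous media.

### Previous results

Nicolaides and Wang [21] proved error estimates for the time-dependent covolume scheme, and Chung, Du and Zou [7] treated discontinuous media. Such estimates for regular solutions do not exclude spurious modes. The paper [1] identifies the scheme with mass-lumped finite elements, taking circumcenters inside their tetrahedra, and lists a priori error estimates as future work.

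For scalar problems, finite volume theory gives stability and convergence without shape regularity [12]. See [24] for the DEC treatment of functions. For forms of general degree, the best results I know are the following.

* Zhu, Christiansen, Hu and Hirani [28] prove stability and convergence in two dimensions, on shape-regular Delaunay meshes.
* Guzmán and Potu [15] prove stability and convergence in all dimensions, on shape-regular, uniformly well-centered meshes. Dabetić and Hiptmair [8] treat the Hodge–Dirac problem on well-centered meshes.
* Wasserman [27] treats closed surfaces with uniformly acute triangulations.

These results rest on comparing the diagonal norm with the $L^2$ norm of Whitney forms, and the constants in that comparison depend on mesh quality. Guaranteed lower eigenvalue bounds of the form above are known for nonconforming scalar finite elements [5, 19]. Lower bounds for Maxwell eigenvalues, using edge elements and a computed mesh-dependent constant, are given in [13].

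To my knowledge, even a uniform discrete Poincaré inequality for Maxwell's equations was not known on general three-dimensional Delaunay meshes. On the other hand, [15, 28] allow nonconvex domains. Our proof uses convexity, and we make no claim in that case.

### Method

We encode a mesh and its dual by a convex function, and join two meshes by linear interpolation of these functions. The model is the analogy between convex functions and Kähler potentials [14]. It suggests combining the variation of eigenvalues within a Kähler class (see [2] for functions) with a weighted Bochner–Kodaira inequality (compare [3]). Reciprocal eigenvalues on Riemann surfaces are compared through potentials in [18]. Links between second variations of volume and spectral inequalities appear in [16, 25]. The proof below uses no complex geometry.

## 2. Meshes as convex functions

A *potential* is a maximum $\psi$ of finitely many affine functions on $\mathbb R^n$. Its maximal domains of affinity and their faces form a polyhedral complex. Let $\mathcal K_k$ be the set of $k$-faces that meet $\Omega$, each with a fixed orientation, and let $\mathcal K=\bigcup_k\mathcal K_k$. We call these faces *cells*. Write $\tau\prec\sigma$ if $\tau$ is a facet of $\sigma$, and $[\sigma:\tau]=\pm1$ for the incidence number. Any face containing a cell is itself a cell.

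The *dual cell* $\tau^*$ is the subdifferential $\partial\psi(p)$ at any relative interior point $p$ of $\tau$. It is the convex hull of the gradients of $\psi$ on the $n$-cells containing $\tau$. We use the standard facts of polyhedral Legendre duality:

* $\tau^*$ is a polytope of dimension $n-\dim\tau$, orthogonal to $\tau$. Its faces are the $\sigma^*$ with $\sigma\supset\tau$.
* If $\tau\prec\sigma$, the outer normal of $\tau^*$ at its facet $\sigma^*$ is the unit vector $n_{\tau\sigma}$ that is tangent to $\sigma$, is normal to $\tau$, and points into $\sigma$. The corresponding support number is the slope of $\psi|_\sigma$ in the direction $n_{\tau\sigma}$.

Write $|\tau|$ for the volume of $\tau\cap\Omega$, and $|\tau^*|$ for the volume of all of $\tau^*$. Points have volume one. On the space $C^k(\psi)$ of real functions on $\mathcal K_k$, put
$$\langle u,v\rangle=\sum_\tau\frac{|\tau^*|}{|\tau|}u(\tau)v(\tau),\qquad du(\sigma)=\sum_{\tau\prec\sigma}[\sigma:\tau]u(\tau).$$
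The adjoint of $d$ is
$$\delta u(\rho)=\frac{|\rho|}{|\rho^*|}\sum_{\tau\succ\rho}[\tau:\rho]\frac{|\tau^*|}{|\tau|}u(\tau).\tag{1}$$
Let $\lambda_j^k(\psi)$ be the positive eigenvalues of $\delta d$ on $C^k(\psi)$, continued by $\infty$.

This cochain complex computes cohomology with compact supports. Hence:

**(F)** For a polyhedral subdivision of an $m$-dimensional relatively open convex set, the complex formed by the faces meeting the set is exact in degrees below $m$. An $m$-cochain is exact if and only if its values on coherently oriented cells sum to zero.

Put $q(p)=|p|^2/2$ and define $\lambda_j^k(q)=\lambda_j^k(\Omega)$. Write $\operatorname{osc}f=\sup_\Omega f-\inf_\Omega f$.

**Theorem 2.** *Let $\Omega$ be bounded, open and convex. Let each of $\psi_0,\psi_1$ be a potential or the function $q$. Then, for all $j\ge1$ and $0\le k<n$,*
$$\left|\frac1{\lambda_j^k(\psi_0)}-\frac1{\lambda_j^k(\psi_1)}\right|\le2\operatorname{osc}(\psi_1-\psi_0).\tag{2}$$

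The proof occupies Sections 3–6.

*Proof of Theorem 1.* For a Delaunay $n$-cell $T$ with circumcenter $c_T$ and circumradius $\varrho_T$, the function
$$\ell_T(p)=q(p)+\tfrac12\big(\varrho_T^2-|p-c_T|^2\big)$$
is affine with gradient $c_T$. It equals $q$ at the vertices of $T$. By the empty sphere property, it is smaller than $q$ at all other vertices. So $\psi=\max_T\ell_T$ equals $\ell_T$ on $T$, and $C^\bullet(\psi)$ is the Delaunay–Voronoi complex.

Let $T$ lie in the ball of radius $r$ about $z$, and let $p=\sum t_ip_i$ be a convex combination of its vertices. Then
$$0\le\psi(p)-q(p)=\tfrac12\Big(\sum t_i|p_i-z|^2-|p-z|^2\Big)\le\tfrac12r^2 .$$
Apply (2). ∎

**Corollary 3.** *Let $X$ be a finite set such that every point of $\Omega$ is within distance $r$ of $X$. Take cochains on those Delaunay faces $\sigma$ of $X$ whose Voronoi face $V_\sigma$ meets $\Omega$, with weights $\operatorname{vol}(V_\sigma\cap\Omega)/\operatorname{vol}(\sigma)$. Then the inequality of Theorem 1 holds, with natural boundary conditions in the continuous problem.*

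*Proof.* Take $\psi(p)=\max_{x\in X}(x\cdot p-|x|^2/2)=q(p)-\frac12\operatorname{dist}(p,X)^2$. Its cells are Voronoi faces, and their duals are Delaunay faces. By (1), the map $u(\tau)\mapsto|\tau^*|u(\tau)/|\tau|$ is an isometry onto the stated cochain spaces that carries $\delta$ to the coboundary, up to signs. In the continuum, the Hodge star likewise carries $\delta$ to the exterior derivative without boundary conditions. For eigenvalues in degree $k$, apply (2) in degree $n-1-k$. ∎

For $N$ independent random points with density bounded below on $\Omega$, the usual covering estimate gives $r^2=O((\log N/N)^{2/n})$ almost surely.

**Sharpness.** For the uniform mesh of $(0,\pi)$ with spacing $2r$, the eigenvalues are $\sin^2(jr)/r^2$ for $0<jr<\pi/2$. The left side in Theorem 1 is then $r^2(\sin^{-2}(jr)-(jr)^{-2})\ge r^2/3$, so second order is optimal. Letting $jr\to\pi/2$ shows that the constant $1$ cannot be lowered below $1-4/\pi^2\approx0.59$.

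## 3. A discrete Bochner inequality

We need the classical formulas for moving the facets of a polyhedron.

**Lemma 4.** *Let $P=\{x\in\mathbb R^m:\nu_i\cdot x\le b_i\}$ be an $m$-dimensional polyhedron with distinct facets $F_i$ and unit normals $\nu_i$. Let $G$ be smooth with compact support, and let $V(t)$ be its integral over $\{\nu_i\cdot x\le b_i+tz_i\}$. Then $V'(0)=\sum_iz_i\int_{F_i}G$, and*
$$V''(0)=\sum_iz_i^2\int_{F_i}\partial_{\nu_i}G+\sum_{i<j}\frac{2z_iz_j-(z_i^2+z_j^2)\cos\theta_{ij}}{\sin\theta_{ij}}\int_{F_i\cap F_j}G .$$
*The last sum is over pairs meeting in an $(m-2)$-face, and $\theta_{ij}$ is the angle between $\nu_i$ and $\nu_j$.*

*Proof.* The first formula is the usual first variation, and it holds for all small $t$. To differentiate it, note that the hyperplane of $F_i$ moves with velocity $z_i\nu_i$. This gives the first sum. Within that hyperplane, the constraint $j$ moves outward with speed $(z_j-z_i\cos\theta_{ij})/\sin\theta_{ij}$. Apply the first variation formula there. Each $(m-2)$-face lies in exactly two facets, and constraints that meet $F_i$ in a set of smaller dimension contribute zero. Adding the terms $(i,j)$ and $(j,i)$ gives the second sum. ∎

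Fix a potential, and let $f$ be continuous and affine on each cell. Define
$$a_\tau(f)=\sum_{\sigma\succ\tau}|\sigma^*|\,\partial_{n_{\tau\sigma}}(f|_\sigma),\qquad Q_f(u)=\sum_{\tau\in\mathcal K_k}\frac{a_\tau(f)}{|\tau|}u(\tau)^2 .$$
By the first variation formula applied to $\tau^*$, the number $a_\tau(f)$ is the derivative of $|\tau^*|$ when $\psi$ moves in the direction $f$. Thus $Q_f(u)$ is the derivative of $\|u\|^2$. It is linear in $f$ and vanishes for constant $f$.

Let $M_f$ be the operator that multiplies $u(\tau)$ by the mean of $f$ over $\tau\cap\Omega$.

**Proposition 5.** *If $f\ge0$ on $\Omega$, then for $0\le k\le n$ and $u\in C^k(\psi)$,*
$$-Q_f(u)\le2\langle du,dM_fu\rangle-\langle M_f\,du,du\rangle+\langle M_f\,\delta u,\delta u\rangle .\tag{3}$$

*Proof.* By adding a small constant we may assume $f>0$ on $\overline\Omega$. Since $\Omega$ is convex, there are smooth log-concave functions $0\le W\le1$, compactly supported in $\Omega$, that tend to $1$ pointwise on $\Omega$. For example, convolve the indicator of a slightly smaller convex set with a log-concave mollifier. Fix such a $W$ with positive integral over every cell.

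Put $w_\tau=u(\tau)/|\tau|$. We use these numbers as speeds in two ways.

* For $\sigma\in\mathcal K_{k+1}$, move each facet $\tau\in\mathcal K_k$ outward with speed $[\sigma:\tau]w_\tau$, and keep the other facets fixed. Call the result $\sigma_t$. Extend $f|_\sigma$ affinely, and let $D_\sigma$ be the second derivative of $\int_{\sigma_t}fW$ at $t=0$.
* For $\rho\in\mathcal K_{k-1}$, move each facet $\tau^*$ of $\rho^*$ outward with speed $[\tau:\rho]w_\tau$. Let $D_\rho^*$ be the second derivative of its volume at $t=0$.

*Step 1: an exact cancellation.* We claim that
$$\sum_\sigma|\sigma^*|\,D_\sigma+\sum_\rho D^*_\rho\int_\rho fW=-\sum_\tau w_\tau^2\,a_\tau(f)\int_\tau W .\tag{4}$$

Expand the left side by Lemma 4. The codimension-two terms of both sums are indexed by pairs $\rho\subset\sigma$, and both carry the factor $|\sigma^*|\int_\rho fW$. Exactly two cells $\tau_1,\tau_2$ lie between $\rho$ and $\sigma$. Let $\alpha$ be the angle between $n_{\rho\tau_1}$ and $n_{\rho\tau_2}$, which are the relevant outer normals of $\rho^*$. The outer normals of $\sigma$ at $\tau_1,\tau_2$ then make the angle $\pi-\alpha$.

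Write $w_i=w_{\tau_i}$, $x_i=[\sigma:\tau_i]w_i$ and $y_i=[\tau_i:\rho]w_i$. The identity $d^2=0$ gives $x_1x_2=-y_1y_2$. The total coefficient of the pair is therefore
$$\frac{2x_1x_2+(w_1^2+w_2^2)\cos\alpha}{\sin\alpha}+\frac{2y_1y_2-(w_1^2+w_2^2)\cos\alpha}{\sin\alpha}=0 .$$

The outer normal of $\sigma$ at $\tau$ is $-n_{\tau\sigma}$, so what remains is
$$-\sum_\tau w_\tau^2\sum_{\sigma\succ\tau}|\sigma^*|\int_\tau\partial_{n_{\tau\sigma}}(fW).$$
The terms containing $\nabla W$ cancel, because $\sum_{\sigma\succ\tau}|\sigma^*|n_{\tau\sigma}=0$ by the divergence theorem on $\tau^*$. This proves (4).

*Step 2: dual cells.* Prékopa's theorem [23] states that a marginal of a log-concave function is log-concave. In particular, the volume of the moving polytope $\rho^*$ is log-concave in $t$. By (1), its first derivative is $|\rho^*|\,\delta u(\rho)/|\rho|$. Hence
$$D_\rho^*\le|\rho^*|\,\delta u(\rho)^2/|\rho|^2 .\tag{5}$$

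*Step 3: primal cells.* Let $I_0(t)=\int_{\sigma_t}W$ and $I_1(t)=\int_{\sigma_t}fW$. For any $c\in\mathbb R$, the function
$$(p,t)\mapsto\mathbf 1_{\sigma_t}(p)\,(f(p)+ct)_+\,W(p)$$
is log-concave. So $F(t)=I_1(t)+ctI_0(t)$ is log-concave near $t=0$.

Evaluate everything at $t=0$. Put $g=I_0'/I_0$, and choose $c$ so that $cI_0=gI_1-I_1'$. Then $F'=gF$, so
$$D_\sigma+2cI_0'=F''\le (F')^2/F=g^2I_1 .$$
Since $cI_0'=g(gI_1-I_1')$, we obtain
$$D_\sigma\le2gI_1'-g^2I_1 .\tag{6}$$

Insert (5) and (6) in (4), and let $W\to\mathbf 1_\Omega$. Then $g\to du(\sigma)/|\sigma|$, $I_1'\to(dM_fu)(\sigma)$ and $I_1\to\int_{\sigma\cap\Omega}f$. The right side of (4) tends to $-Q_f(u)$. This gives (3). ∎

## 4. A criterion for convergence of eigenvalues

We will pass to a limit several times, using a version of the classical theory of discrete convergence and discrete compactness [4, 26].

Let $H,H_N$ be Hilbert spaces. Let $J_N$ be linear maps from a dense subspace of $H$ to $H_N$, with $\|J_N\varphi\|\to\|\varphi\|$. For $u_N\in H_N$, write $u_N\to u$ if
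$$\limsup_N\|u_N-J_N\varphi\|\to0\quad\text{as }\varphi\to u.$$
This convergence respects linear combinations and inner products. Let $H',H_N'$ be a second such family.

Let $A:H\to H'$ and $A_N:H_N\to H_N'$ be closed, densely defined operators with closed ranges and compact pseudo-inverses. Let $\lambda_j(A)$ be the $j$-th positive eigenvalue of $A^*A$, or $\infty$ if there is none. It is the $j$-th min–max value of $\|Au\|^2/\operatorname{dist}(u,\ker A)^2$ on $\operatorname{dom}A/\ker A$.

**Lemma 6.** *Assume the following.*

* **(a)** *For each $u$ in a core of $A$, there are $u_N\to u$ with $A_Nu_N\to Au$.*
* **(b)** *For each $y$ in a core of $A^*$, there are $y_N\to y$ with $A_N^*y_N\to A^*y$.*
* **(c)** *If $v_N\in\operatorname{ran}A_N$ is bounded, every subsequence has a further subsequence along which $v_N=A_Nu_N$ with $u_N$ convergent.*

*Then $1/\lambda_j(A_N)\to1/\lambda_j(A)$ for every $j$.*

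*Proof.* A diagonal argument extends (a) and (b) to the full domains.

Suppose $\lambda_j(A)<\infty$. Each $u$ in the span of the first $j$ eigenvectors equals $A^*y$, with $y$ linear in $u$. Choose $u_N$ and $y_N$ by (a) and (b), linearly in $u$. Uniformly for $\|u\|=1$, we have $\|A_Nu_N\|\to\|Au\|$ and
$$\operatorname{dist}(u_N,\ker A_N)\ge\langle u_N,A_N^*y_N\rangle/\|A_N^*y_N\|\to1 .$$
Hence $\limsup\lambda_j(A_N)\le\lambda_j(A)$.

By (c), the pseudo-inverses $A_N^+$ are uniformly bounded. So every $z\in\ker A$ is a limit of elements of $\ker A_N$: take $z_N$ from (a) and subtract $A_N^+A_Nz_N$.

Now suppose $\lambda_j(A_N)\to\Lambda<\infty$ along a subsequence. The uniform bound gives $\Lambda>0$. Let $v_N^1,\dots,v_N^j$ be orthonormal eigenvectors of $A_NA_N^*$ for its first $j$ positive eigenvalues. By (c), we may assume $v_N^i=A_Nu_N^i$ with $u_N^i\to u^i$. For $c\in\mathbb R^j$, put $u_N=\sum c_iu_N^i$ and $u=\sum c_iu^i$.

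By (b), $|\langle u,A^*y\rangle|=\lim|\langle A_Nu_N,y_N\rangle|\le|c|\,\|y\|$. So $u\in\operatorname{dom}A$ and $\|Au\|\le|c|$. Also $\operatorname{dist}(u_N,\ker A_N)^2\ge|c|^2/\lambda_j(A_N)$. Approximating elements of $\ker A$ as above gives $\operatorname{dist}(u,\ker A)^2\ge|c|^2/\Lambda$. Hence $\lambda_j(A)\le\Lambda$. ∎

## 5. Comparing two meshes

In this section we prove (2) for two potentials. Fix $k$, and put $\psi_s=(1-s)\psi_0+s\psi_1$. Let $b=\operatorname{osc}(\psi_1-\psi_0)$, and let $f$ be $\psi_1-\psi_0$ plus a constant, chosen so that $0\le f\le b$ on $\Omega$.

### The interior of the path

For $0<s<1$, the complex of $\psi_s$ is the common refinement of the two given complexes. In particular it does not depend on $s$. The dual cells are Minkowski combinations, so their volumes are positive polynomials in $s$. By Rellich's theorem [17, Ch. II, §6], the positive eigenvalues and their eigenvectors can be arranged in analytic branches.

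Let $\lambda(s)$ be such a branch. At a given $s$, let $u$ be its unit eigenvector and put $v=du/\sqrt\lambda$. Then
$$\|v\|=1,\qquad\delta u=0,\qquad dv=0,\qquad\delta v=\sqrt\lambda\,u .$$
The coboundary does not depend on $s$, so differentiating the Rayleigh quotient gives
$$\lambda'=\lambda\,\big(Q_f(v)-Q_f(u)\big).$$

Let $g$ be either $f$ or $b-f$. Apply (3) to $u$ with weight $g$, and to $v$ with weight $b-g$:
$$-Q_g(u)\le\lambda\big(2\langle M_gu,u\rangle-\langle M_gv,v\rangle\big),\qquad Q_g(v)\le\lambda\big(b-\langle M_gu,u\rangle\big).$$
Adding these gives
$$Q_g(v)-Q_g(u)\le\lambda\big(b+\langle M_gu,u\rangle-\langle M_gv,v\rangle\big)\le2b\lambda .$$
The two choices of $g$ together give $|\lambda'|\le2b\lambda^2$, that is, $|(1/\lambda)'|\le2b$. Sorting the branches preserves this Lipschitz bound. So each $1/\lambda_j^k(\psi_s)$ is $2b$-Lipschitz on $(0,1)$.

### The endpoints

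At $s=0$ and $s=1$ some dual cells collapse, and continuity has to be proved. Since $\lambda_j^k(c\psi)=\lambda_j^k(\psi)/c$ for $c>0$, the following lemma suffices.

**Lemma 7.** *For potentials $\psi$ and $\chi$, we have $1/\lambda_j^k(\psi+\varepsilon\chi)\to1/\lambda_j^k(\psi)$ as $\varepsilon\downarrow0$.*

*Proof.* The *carrier* of a cell $\tau$ of the common refinement is the smallest cell $\sigma$ of $\psi$ containing it. Its *level* is $m(\tau)=\dim\sigma$. Call $\tau$ *principal* if $m(\tau)=\dim\tau$, and in that case orient it like $\sigma$.

The dual cell of $\tau$ is $\sigma^*+\varepsilon Y$, where $Y$ is the subdifferential of $\chi$ on $\tau$. Dilate by $1/\varepsilon$ the $m(\tau)-\dim\tau$ directions tangent to $\sigma$ and normal to $\tau$. Up to translation, the result converges to the product of $\sigma^*$ with the projection of $Y$ on those directions. That projection has full dimension, because the dual cell does. Hence
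$$|\tau^*|=\varepsilon^{m(\tau)-\dim\tau}(c_\tau+o(1)),\qquad c_\tau>0,\tag{7}$$
with $c_\tau=|\sigma^*|$ for principal $\tau$.

Let $S:C^\bullet(\psi+\varepsilon\chi)\to C^\bullet(\psi)$ sum the values on the principal cells with a given carrier. Then $Sd=dS$. The adjoint is
$$S^*u(\tau)=\frac{|\sigma^*|}{|\tau^*|}\frac{|\tau|}{|\sigma|}u(\sigma)$$
on principal cells, and zero elsewhere. We apply Lemma 6 to $d$, with $J_\varepsilon=S^*$. By (7), $\|J_\varepsilon u\|\to\|u\|$. Moreover, any fixed cochain with principal values $|\tau|u(\sigma)/|\sigma|$ converges to $u$, whatever its other values.

*Condition (b)* holds because $\delta S^*=S^*\delta$.

*Condition (a).* For $u\in C^k(\psi)$, give a cochain $Lu$ the principal values just described. For each $(k+1)$-cell $\sigma$ of $\psi$, choose the values of $Lu$ on the $k$-cells with carrier $\sigma$ so that
$$dLu(\tau)=|\tau|\,du(\sigma)/|\sigma|\quad\text{for all $(k+1)$-cells }\tau\subset\sigma .$$
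This is possible by (F), since both sides sum to $du(\sigma)$. Set the remaining values to zero. We may take $L$ linear and independent of $\varepsilon$. Then $SL=I$, $Lu\to u$ and $dLu\to du$.

*Condition (c).* Let $v_\varepsilon$ be bounded exact $(k+1)$-cochains. Then $Sv_\varepsilon$ is bounded and exact in a fixed finite-dimensional space. Along a subsequence, $Sv_\varepsilon=du_\varepsilon$ with $u_\varepsilon$ convergent. The cochain $z=v_\varepsilon-dLu_\varepsilon$ is bounded and closed, and $Sz=0$.

We solve $dy=z$ level by level, starting with $y=0$ on level $k$. Suppose $z-dy$ vanishes on all levels below $m$, where $m\ge k+1$, and let $\sigma$ be an $m$-cell of $\psi$. On the cells with carrier $\sigma$, the residual $z-dy$ is a cocycle of the subdivision of $\operatorname{relint}\sigma\cap\Omega$. If $m=k+1$, its sum is $Sz(\sigma)=0$. By (F) it is exact in all cases. We define $y$ on these cells using a fixed linear right inverse of the coboundary. This does not affect lower levels or other carriers of dimension $m$.

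The values of $y$ on level $m$ are thus fixed linear combinations of the values of $z$ on levels at most $m$. By (7), these are $O(\varepsilon^{-(m-k-1)/2})$. The $k$-cells of level $m$ have weights $O(\varepsilon^{m-k})$, so $\|y\|^2=O(\varepsilon)$. Therefore $v_\varepsilon=d(Lu_\varepsilon+y)$, and $Lu_\varepsilon+y$ converges. ∎

This proves (2) for two potentials.

## 6. Comparing a mesh with the continuum

Any two meshes can now be compared. It is therefore enough to find one sequence of potentials that tends to $q$ and has convergent eigenvalues.

### Consistency

Put $h=h(\psi)=\operatorname{ess\,sup}_\Omega|\nabla\psi(p)-p|$. For a Delaunay mesh this is the largest circumradius. We have $|x-p|\le h$ for all $p\in\sigma\cap\Omega$ and $x\in\sigma^*$.

Let $e_\sigma$ be the unit $k$-vector of $\sigma$. Define the primal and dual interpolants
$$Ru(\sigma)=\int_{\sigma\cap\Omega}u,\qquad\widetilde Ru(\sigma)=\frac{|\sigma|}{|\sigma^*|}\int_{\sigma^*}u(x)(e_\sigma)\,dx .$$
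For smooth forms on $\mathbb R^n$,
$$dRu=R\,du,\qquad\delta\widetilde Ru=\widetilde R\,\delta u .\tag{8}$$
The first identity is Stokes' theorem. It requires that $u$ be supported in $\Omega$, or that $\Omega$ be a polytope and $u$ have zero tangential trace. The second needs no boundary condition. It follows from (1), the relation $[\tau:\rho]e_\tau=-n_{\rho\tau}\wedge e_\rho$, and the divergence theorem on $\rho^*$.

**Lemma 8.** *Let $C_0^2=2^n\operatorname{vol}(\Omega+B_{h/2})$. Then*
$$\|Ru-\widetilde Ru\|\le C_0\,h\operatorname{Lip}(u).\tag{9}$$
*If $h\to0$, then $\|Ru\|\to\|u\|_{L^2(\Omega)}$ for every form $u$ continuous on $\overline\Omega$.*

*Proof.* By Minty's theorem [20], each $z\in\mathbb R^n$ is uniquely of the form $(p+x)/2$ with $x\in\partial\psi(p)$, and the maps $p(z)$, $x(z)$ are $2$-Lipschitz. The set $U=\{z:p(z)\in\Omega\}$ is tiled by the orthogonal products $\frac12(\sigma\cap\Omega)+\frac12\sigma^*$, for $\sigma\in\mathcal K$. This is the mixed complex of [11]. Therefore, for $g\ge0$,
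$$\sum_{\sigma\in\mathcal K}|\sigma^*|\int_{\sigma\cap\Omega}g=2^n\int_Ug(p(z))\,dz .\tag{10}$$
On $U$ we have $|p(z)-z|=|x(z)-z|\le h/2$, so $U\subset\Omega+B_{h/2}$. Taking $g=1$ gives $\sum|\sigma||\sigma^*|\le C_0^2$. The means of $u(e_\sigma)$ over $\sigma\cap\Omega$ and over $\sigma^*$ differ by at most $h\operatorname{Lip}(u)$. This proves (9).

The set $U$ contains every $z\in\Omega$ with $\operatorname{dist}(z,\partial\Omega)>h/2$. Indeed, $p(z)$ minimizes the convex function $\psi(p)+q(p)-2z\cdot p$. On a sphere $|p-z|=t$ inside $\Omega$ with $t>h/2$, this function has radial derivative at least $2t-h>0$.

Let $u$ be smooth and compactly supported in $\Omega$. On the tile of $\sigma$, the maps $p$ and $x$ have ranks $\dim\sigma$ and $n-\dim\sigma$. So the form $p^*u\wedge x^*(\star u)$ vanishes there unless $\dim\sigma=k$, and integration over the remaining tiles gives
$$\langle Ru,\widetilde Ru\rangle=\int_Up^*u\wedge x^*(\star u).$$
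As $h\to0$, the integrand is supported in a fixed compact subset of $\Omega$. The maps $p$ and $x$ tend to the identity locally uniformly in $\Omega$, with bounded Lipschitz constants. Hence the minors of $D(p,x)$ converge weak-$*$ [9, Ch. 8], and the integral tends to $\int_\Omega u\wedge\star u$. By (9), $\|Ru\|\to\|u\|_{L^2}$.

Finally, (10) gives $\limsup\|Ry\|^2\le2^n\|y\|_{L^2}^2$ for every continuous $y$. The general case follows by density. ∎

From now on we take $J_N=R$. Compactly supported smooth forms are a core for $d$, and restrictions of smooth forms on $\mathbb R^n$ are a core for $\delta$. So (8) and Lemma 8 show that **(a) and (b) hold for every sequence of potentials with $h\to0$.**

### A reference sequence

**Lemma 9.** *If $\overline\Omega$ is a polytope with rational vertices, there are potentials $\psi_N\to q$, uniformly on $\Omega$, with $1/\lambda_j^k(\psi_N)\to1/\lambda_j^k(\Omega)$.*

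*Proof.* Choose finitely many $\nu_i\in\mathbb Z^n$ and $c_i>0$ with $\sum c_i\nu_i\nu_i^T=I$, where the $\nu_i$ include the coordinate vectors and a normal to each facet of $\Omega$. To do so, give the facet normals small coefficients. The remaining matrix is strictly diagonally dominant. It is therefore a combination of the $e_ae_a^T$ with positive coefficients and the $(e_a\pm e_b)(e_a\pm e_b)^T$ with nonnegative ones.

Let $\phi$ be the piecewise linear interpolant of $t^2/2$ at the integers, and put $\Psi_0(p)=\sum c_i\phi(\nu_i\cdot p)$. Then $\Psi_0-q$ is $\mathbb Z^n$-periodic. The cells of $\Psi_0$ are cut out by the hyperplanes $\nu_i\cdot p\in\mathbb Z$, and each lies in a unit cube.

Assign generic $2\mathbb Z^n$-periodic heights to the vertices. On each cell, let $\theta$ be the largest convex function with these vertex values. This defines a continuous periodic function whose affine pieces triangulate each cell [10, Ch. 2]. There are finitely many facets modulo the period. So for small $\eta>0$, the function $\Psi=\Psi_0+\eta\theta$ has a positive slope jump across every facet of this triangulation. Hence $\Psi$ is convex, and its cells are exactly these simplices.

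Let $N$ run through the multiples of a common denominator of the vertices of $\Omega$. Put $\psi_N(p)=N^{-2}\Psi(Np)$, keeping only the finitely many affine pieces active near $\overline\Omega$. Then $\psi_N-q=O(N^{-2})$ on $\Omega$, and $h(\psi_N)=O(N^{-1})$. The facets of $\Omega$ lie in the rescaled hyperplanes, so the complex of $\psi_N$ triangulates $\overline\Omega$.

Up to translation and scaling by $1/N$, there are finitely many primal and dual cells. Let $\widehat u$ be the Whitney form of a cochain $u$. By scaling, both $\|u\|^2$ and $\|\widehat u\|_{L^2}^2$ are uniformly equivalent to $N^{2k-n}\sum u(\sigma)^2$.

It remains to check (c). By Christiansen and Winther [6], on shape-regular triangulations there are projections $\pi_N$ onto the Whitney forms with zero trace that commute with $d$ and are uniformly bounded in $L^2$. Let $v_N$ be bounded and exact. The continuous pseudo-inverse $d^+$ is compact, so along a subsequence $y_N=d^+\widehat{v_N}$ converges in $L^2$ to some $y$. Define $u_N$ by $\widehat{u_N}=\pi_Ny_N$. Then $du_N=v_N$. For smooth compactly supported $\varphi$,
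$$\|u_N-R\varphi\|\le C\big\|\pi_N(y_N-\widehat{R\varphi})\big\|_{L^2}\le C'\big\|y_N-\widehat{R\varphi}\big\|_{L^2}\to C'\|y-\varphi\|_{L^2}.$$
So $u_N\to y$, and Lemma 6 applies. ∎

### Completion of the proof of Theorem 2

For a rational polytope, apply Section 5 to $\psi$ and $\psi_N$, and let $N\to\infty$. This gives (2) for the pair $\psi,q$.

For general convex $\Omega$, translate so that $0\in\Omega$. This changes $q$ by an affine function, which we may also add to $\psi$ without changing any eigenvalue. Choose open rational polytopes with $(1-1/N)\Omega\subset\Omega_N\subset\Omega$. For a fixed potential and large $N$, the same faces meet $\Omega_N$ and $\Omega$, and their clipped volumes converge. So the discrete eigenvalues converge.

For the continuous eigenvalues, use Lemma 6 with $J_N$ the restriction to $\Omega_N$. Conditions (a) and (b) are immediate on the cores above. For (c), let $g$ and $g_N$ be the gauge functions of $\Omega$ and $\Omega_N$. The maps $G_N(p)=g_N(p)\,p/g(p)$ from $\Omega_N$ onto $\Omega$ are uniformly bi-Lipschitz and tend to the identity. Also $DG_N\to I$ almost everywhere, because gradients of convergent convex functions converge almost everywhere. Hence the pullbacks $G_N^*$ are uniformly bounded on $L^2$, and $G_N^*y\to y$, first for continuous $y$ and then for all $y$.

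If $v_N$ is bounded and exact on $\Omega_N$, then $y_N=d^+(G_N^{-1})^*v_N$ converges along a subsequence, and $v_N=d\,G_N^*y_N$. This is (c). We can therefore pass to the limit in (2) on $\Omega_N$. ∎

## 7. Fields and heterogeneous media

Note that $\operatorname{osc}(\psi-q)\le h\operatorname{diam}\Omega$. Convergence of cochains is meant in the sense of Section 4, with $J_N=R$.

**Theorem 10.** *Let $\psi_N$ be any potentials with $h(\psi_N)\to0$, and let $0\le k<n$.*

**(i)** *The eigenspaces converge. For each positive exact eigenvalue, the discrete eigenvectors with the same indices span a space with an orthonormal basis converging to a basis of the exact eigenspace. The discrete compactness property (c) also holds.*

**(ii)** *Let $\alpha,\beta$ be functions on $\mathbb R^n$ that are continuous almost everywhere and bounded above and below by positive constants. Multiply the weight of each $k$-cell $\sigma$ by any number between the infimum and the supremum of $\alpha$ within distance $h$ of $\sigma\cap\Omega$. Do the same with $\beta$ on $(k+1)$-cells. Then the $j$-th positive discrete eigenvalue converges to the $j$-th positive eigenvalue of $\delta(\beta\,du)=\lambda\alpha u$.*

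*Now let $\Omega$ be a convex polytope, $\psi$ a potential with $h\le1$, and $u\in C_c^3(\mathbb R^n)$ a $k$-form with zero tangential trace on $\partial\Omega$.*

**(iii)** *Let $\omega>0$ and $\gamma=\inf_j|1-\omega^2/\lambda_j^k(\Omega)|>0$. If $4\omega^2\operatorname{osc}(\psi-q)\le\gamma$, then $(\delta d-\omega^2)u_h=\widetilde R(\delta du-\omega^2u)$ has a unique solution, and $e=Ru-u_h$ satisfies*
$$\big(\|de\|^2+\omega^2\|e\|^2\big)^{1/2}\le\frac{5C_0}{\gamma}\,h\,\big(\operatorname{Lip}(du)+\omega\operatorname{Lip}(u)\big).$$

**(iv)** *Suppose $\delta u$ also has zero tangential trace, and let $\Delta=d\delta+\delta d$. Then $\Delta u_h=R\Delta u$ has a unique solution, and $e=Ru-u_h$ satisfies $\|e\|+\|de\|\le C(\Omega)\,h\,\|u\|_{C^3}$.*

For Maxwell's equations, $\alpha$ in (ii) is the permittivity and $\beta$ is the inverse permeability. The mesh need not fit the material interfaces.

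*Proof.* (i) Let $u$ be an exact eigenform with eigenvalue $\mu^2>0$, and put $v=du/\mu$. By (a) and (b), there are $u_N\to u$ and $v_N\to v$ with $du_N-\mu v_N\to0$ and $\delta v_N-\mu u_N\to0$. Apply the spectral theorem to the self-adjoint operator $(u,v)\mapsto(\delta v,du)$. It shows that $u_N$ lies within $o(1)$ of the discrete spectral subspace for any fixed neighborhood of $\mu^2$. For a small neighborhood and large $N$, Theorem 2 shows that this subspace has the same dimension as the exact eigenspace. This proves convergence of the eigenspaces.

Next let $du_N$ be bounded, with $u_N\perp\ker d$. By Theorem 2, $u_N$ is bounded. Along a diagonal subsequence, its component in each of the above spectral subspaces converges. Its component beyond index $J$ has squared norm at most $\|du_N\|^2/\lambda_{J+1}^k(\psi_N)$. The upper limit of this quantity in $N$ tends to zero as $J\to\infty$. So $u_N$ converges, which is (c).

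(ii) Let $\alpha_N,\beta_N$ be the diagonal multiplication operators, and let $s=\pm\frac12$. For continuous forms $u$ and $y$, (10) gives
$$\|\alpha_N^sRu-Ry\|^2\le2^n\int_U\ \sup_{|z'-z|<4h}\big|\alpha(z')^su(p(z))-y(p(z))\big|^2dz\ \longrightarrow\ 2^n\|\alpha^su-y\|_{L^2}^2 .$$
By density and uniform boundedness, $u_N\to u$ implies $\alpha_N^su_N\to\alpha^su$. The same holds for $\beta$. So (a), (b) and (c) pass from $d$ to the operators $A_N=\beta_N^{1/2}d\,\alpha_N^{-1/2}$ and $A=\beta^{1/2}d\,\alpha^{-1/2}$. Apply Lemma 6.

(iii) Put $\mathcal E=R-\widetilde R$. By (8),
$$(\delta d-\omega^2)e=\delta\,\mathcal E(du)-\omega^2\mathcal E(u).$$
Theorem 2 gives $|1-\omega^2/\lambda|\ge\gamma/2$ for each positive discrete eigenvalue $\lambda$. Since $\gamma\le1$, it follows that $(\lambda+\omega^2)/|\lambda-\omega^2|\le1+4/\gamma\le5/\gamma$. This bound also holds for $\lambda=0$. Expanding in singular vectors of $d$ and using Cauchy–Schwarz gives
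$$\|de\|^2+\omega^2\|e\|^2\le(5/\gamma)^2\big(\|\mathcal E(du)\|^2+\omega^2\|\mathcal E(u)\|^2\big).$$
Now use (9).

(iv) By (F), the discrete $\Delta$ is invertible in degrees $k<n$. By Theorem 2, its inverse is bounded in terms of $\Omega$ alone. By (8),
$$\Delta e=\delta\,\mathcal E(du)-\mathcal E(\delta du)+d\delta\,\mathcal E(u)-d\,\mathcal E(\delta u).$$
The Hodge decomposition shows that $\Delta^{-1}$, $\Delta^{-1}\delta$, $\Delta^{-1}d$ and $\Delta^{-1}d\delta$ are bounded in terms of $\|\Delta^{-1}\|$. So are their compositions with $d$ on the left. Apply (9). ∎
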